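\documentclass[reqno,10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\tL}{\widetilde{\mathbf{L}}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Wightman fields and local nets from the bootstrap]{The bootstrap axioms imply the Wightman and Haag--Kastler axioms in two dimensions}
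\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a unitary, non-chiral, two-dimensional conformal field theory with discrete spectrum, given by its Euclidean operator product expansion and the crossing symmetry of its four-point functions. We prove that it defines Wightman fields, and that these fields generate a local, diffeomorphism covariant net of von Neumann algebras. We assume neither rationality nor any growth condition on the spectrum or the structure constants. The main step is an energy bound with the optimal exponent. It is obtained by testing a four-point function against the generator of a Markovian vector field, which bounds the mean dimension exchanged in the crossed channel in terms of the central charges.
\end{abstract}

\maketitle

\section{Introduction and main results}

The conformal bootstrap, which goes back to Polyakov \cite{Pol} and Belavin--Polyakov--Zamolodchikov \cite{BPZ}, describes a conformal field theory (CFT) by a list of fields and their operator product expansion (OPE). The only constraints are unitarity and the crossing symmetry of the Euclidean four-point functions. In dimension two, this description has been turned into a mathematical definition by Huang--Kong \cite{HK} and, for irrational theories, by Moriwaki \cite{Mo} and Adamo--Moriwaki--Tanimoto \cite{AMT}, under the name of \emph{unitary full vertex operator algebra}.

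A relativistic quantum field theory, on the other hand, consists of operator-valued distributions satisfying the Wightman axioms \cite{SW}, or of a net of operator algebras satisfying the Haag--Kastler axioms. The passage from a conformal Wightman theory to the OPE was studied in the seventies \cite{LM,Mack}. The converse is used whenever the bootstrap is applied in Lorentzian signature, but it has remained an open problem. The Osterwalder--Schrader theorem \cite{OS} does not settle it, since that theorem requires bounds on the $n$-point functions for all $n$, and the bootstrap axioms contain no estimate.

Two results come closest. Kravchuk--Qiao--Rychkov \cite{KQR} derived the Wightman properties of scalar \emph{four-point} functions from the bootstrap axioms in any dimension, and left higher correlation functions open. In dimension two, \cite{AMT} proves the Osterwalder--Schrader axioms for all $n$ under three additional hypotheses: local $C_1$-cofiniteness, polynomial energy bounds, and a polynomial bound on the density of the spectrum. These hold for Narain theories (see also \cite{AGT}). The first of them fails when the chiral algebra is the Virasoro algebra with $c>1$ and the theory has a primary field with $h>0$, which is the situation expected of a typical irrational CFT. The corresponding questions for chiral theories have their own literature, see \cite{CKLW,CTW,HT1,HT2,OAI}. In that case the weights are integers and the commutator of two fields is a finite sum of fields. Neither property is available for the non-chiral theories that are our subject.

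We solve the problem in dimension two, without any of the three hypotheses. The method has points in common with the construction of the Virasoro algebra of Liouville theory by Baverez, Guillarmou, Kupiainen, Rhodes and Vargas \cite{BGKRV}. Instead of the individual modes, these authors use the cone of \emph{Markovian} vector fields, which point into the disk along the unit circle. Such a field is conjugate to a dilation and generates a contraction semigroup, and an arbitrary field is reached by adding a large multiple of the dilation and polarizing. We use a similar cone in an abstract CFT, together with the lower bound on the generator due to Flanagan and Fewster--Hollands \cite{Fla,FH}. The new point is that this lower bound, applied in one channel of a four-point function, is an \emph{upper} bound on the dimensions exchanged in the other channel.

\subsection{Unitary conformal field theories}

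By a \emph{unitary CFT} we mean data $(F,Y,\theta,\Omega)$ with the properties (A1)--(A4) below. They hold in every simple unitary full vertex operator algebra, see \cite[Section 2.2]{AMT}\footnote{The invariant bilinear form of such an algebra is symmetric, by the argument of \cite[Proposition 5.3.6]{FHL}, so that $\theta$ is antiunitary.}, and they are all that we use.

\smallskip
\noindent\textbf{(A1) States.} The space $F$ has a scalar product $\cjg\cdot,\cdot\cjd$, antilinear in the first variable. It carries two commuting representations $(\bL_k)$, $(\tL_k)$ of the Virasoro algebra, with central charges $c,\tilde c\geq0$, such that $\bL_k^*=\bL_{-k}$ and $\tL_k^*=\tL_{-k}$. It is the direct sum of the joint eigenspaces $F_{h,\tilde h}$ of $(\bL_0,\tL_0)$, where $h,\tilde h\geq0$ and $h-\tilde h\in\Z$. The space $F_{0,0}$ is spanned by the unit vector $\Omega$, and $F_{\leq E}:=\bigoplus_{h+\tilde h\leq E}F_{h,\tilde h}$ has finite dimension for all $E$.

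\smallskip
We write $\mc H$ for the Hilbert completion of $F$ and $\widehat F=\prod F_{h,\tilde h}$. The projections on $F_{h,\tilde h}$ and $F_{\leq E}$ are $\Pi_{h,\tilde h}$ and $\Pi_E$. We also set
\[
\bH:=\bL_0+\tL_0,\qquad \bK:=\bL_1+\tL_1,\qquad \sigma:=(-1)^{\bL_0-\tL_0}.
\]

\noindent\textbf{(A2) Fields.} For $z\in\C\setminus\{0\}$ there is a bilinear map $(a,b)\mapsto Y(a,z)b$ from $F\times F$ to $\widehat F$. If $a,b$ have weights $(h_a,\tilde h_a)$ and $(h_b,\tilde h_b)$, then
\[
\Pi_{h,\tilde h}Y(a,z)b=z^{h-h_a-h_b}\,\bar z^{\tilde h-\tilde h_a-\tilde h_b}\,\Pi_{h,\tilde h}Y(a,1)b .
\]
Moreover $Y(\Omega,z)=\mathrm{Id}$, $Y(a,z)b=e^{z\bL_{-1}+\bar z\tL_{-1}}Y(b,-z)a$, and
\begin{equation}\label{comm}
[\bL_k,Y(a,z)]=\sum_{j\geq-1}\binom{k+1}{j+1}z^{k-j}\,Y(\bL_ja,z),
\end{equation}
together with the same identity for $\tL_k$ and $\bar z$.

\smallskip
\noindent\textbf{(A3) Conjugation.} The map $\theta$ is an antiunitary involution which commutes with $\bL_k,\tL_k$ and satisfies $\theta Y(a,z)b=Y(\theta a,\bar z)\theta b$. The symmetric bilinear form $(a,b):=\cjg\theta a,b\cjd$ satisfies, for real $x\neq0$,
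\begin{equation}\label{inv}
(\psi',Y(a,x)\psi)=\big(Y(e^{x\bK}\sigma|x|^{-2\bH}a,1/x)\psi',\psi\big).
\end{equation}

\noindent\textbf{(A4) Crossing symmetry.} For $a,b,\psi,\psi'\in F$, the series
\[
(\psi',Y(a,z)Y(b,w)\psi),\qquad (\psi',Y(b,w)Y(a,z)\psi),\qquad (\psi',Y(Y(a,z-w)b,w)\psi),
\]
indexed by the intermediate weight, converge absolutely for $|z|>|w|$, $|w|>|z|$ and $|w|>|z-w|$ respectively. Their sums are restrictions of one function on $\{z\neq0,\ w\neq0,\ z\neq w\}$.

\smallskip
Nothing is assumed about correlation functions of five or more fields, or about surfaces of positive genus.

\subsection{Energy bounds}

The following estimate is the basis of the paper.

\begin{theorem}\label{thm:energy}
For every unitary CFT there is a constant $C_F$ such that, for all $E\geq1$ and $a\in F$,
\[
\|\Pi_E\,Y(a,1)\,\Pi_E\|\leq C_F\,\|(10E)^{\bH}a\| .
\]
\end{theorem}

A field of dimension $\Delta=h+\tilde h$ thus has size $\mc O(E^\Delta)$ on states of energy at most $E$. In particular, the polynomial energy bounds assumed in \cite{AMT} always hold. The theorem controls the field as a whole and not one mode at a time, which is why no information on the density of the spectrum will be needed.

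\begin{remark}
The exponent cannot be lowered. If $a$ is a quasi-primary unit vector of dimension $\Delta$, then $\|\Pi_EY(a,1)\Omega\|^2\sim E^{2\Delta}/\Gamma(2\Delta+1)$. The proof also shows that $C_F$ depends only on $c,\tilde c$, on the space $F_{\leq\Lambda}$ and on the four-point functions of its elements, where $\Lambda$ depends only on $c$ and $\tilde c$.
\end{remark}

\subsection{Wightman fields and local algebras}

We use light-cone coordinates $u=t+x$ and $\tilde u=t-x$. The Lorentzian cylinder is the quotient of $\R^2$ by $(u,\tilde u)\sim(u+2\pi,\tilde u-2\pi)$. Two of its points are \emph{spacelike separated} if they have representatives such that
\begin{equation}\label{spacelike}
0<u-u'<2\pi,\qquad 0<\tilde u'-\tilde u<2\pi .
\end{equation}
The Minkowski plane is the square $|u|,|\tilde u|<\pi$, with light-cone coordinates $y=\tan(u/2)$ and $\tilde y=\tan(\tilde u/2)$. For $a\in F$ and $g=\sum_ig_i\otimes a_i$ in the algebraic tensor product $\mc T:=C_c^\infty(\R^2)\otimes F$, we define sesquilinear forms on $F$ by
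\begin{equation}\label{deffield}
a(u,\tilde u):=e^{iu\bL_0+i\tilde u\tL_0}\,Y(a,1)\,e^{-iu\bL_0-i\tilde u\tL_0},\qquad
\phi(g):=\sum_i\int g_i(u,\tilde u)\,a_i(u,\tilde u)\,\dd u\,\dd\tilde u .
\end{equation}
Since spins are integers, $a(u,\tilde u)$ depends only on the point of the cylinder. Let $\mc D\subset\mc H$ be the Fr\'echet space of smooth vectors of $\bH$, with norms $\|\xi\|_s=\|(1+\bH)^s\xi\|$.

\begin{theorem}\label{thm:wightman}
Every unitary CFT has the following properties.\\
1) For $g\in\mc T$, $\phi(g)$ extends to a continuous operator $\mc D\to\mc D$, with formal adjoint $\phi(e^{\bK}\sigma\theta g)$. For each $a\in F$, the map $g\mapsto\phi(g\otimes a)$ is an operator-valued distribution.\\
2) If $g,g'\in\mc T$ have spacelike separated supports, then $[\phi(g),\phi(g')]=0$ on $\mc D$.\\
3) For all $n$, the vacuum expectation values $\cjg\Omega,\phi(g_1)\cdots\phi(g_n)\Omega\cjd$ are the boundary values of the analytic continuation in time of the Euclidean $n$-point functions on the cylinder.\\
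4) The fields $(\dd u/\dd y)^{h}(\dd\tilde u/\dd\tilde y)^{\tilde h}a(u,\tilde u)$, with $a\in F_{h,\tilde h}$ quasi-primary, satisfy the G{\aa}rding--Wightman axioms on the Minkowski plane.
\end{theorem}

Commutation on a dense domain does not in general imply commutation of the associated bounded operators, so the Haag--Kastler axioms require a further argument. A \emph{double cone} is a product $O=I\times\tilde I$ of open intervals of length less than $2\pi$. Let $\mc A(O)$ be the von Neumann algebra generated by the closures of the $\phi(g)$ with $\supp g\subset O$. Let $\mc G$ be the group of increasing diffeomorphisms of $\R$ that commute with the translation by $2\pi$, and let $U,\tilde U$ be its projective representations obtained by integrating $(\bL_k)$ and $(\tL_k)$.

\begin{theorem}\label{thm:net}
For every unitary CFT, $O\mapsto\mc A(O)$ is a local conformal net on the Lorentzian cylinder:\\
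1) If $O$ and $O'$ are spacelike separated, then $\mc A(O)$ and $\mc A(O')$ commute.\\
2) For $\gamma,\tilde\gamma\in\mc G$, conjugation by $U(\gamma)\tilde U(\tilde\gamma)$ maps $\mc A(I\times\tilde I)$ onto $\mc A(\gamma I\times\tilde\gamma\tilde I)$. It acts trivially on this algebra if $\gamma$ and $\tilde\gamma$ are the identity on $I$ and $\tilde I$.\\
3) The vector $\Omega$ is cyclic for each $\mc A(O)$, and it spans the space of M\"obius invariant vectors.
\end{theorem}

Besides \cite{Fla,FH} and the notion of a Markovian vector field from \cite{BGKRV}, we borrow two ideas. The absorption of heavy states by light ones in a sum with two positive expansions is in the spirit of the work of Hartman--Keller--Stoica \cite{HKS} on the torus partition function. The route from a global energy bound to a local one, and from there to commuting algebras, is due to Carpi--Tanimoto--Weiner \cite{CTW} in the chiral case. They start from an assumed bound on the zero mode of a primary field, which we replace by Theorem \ref{thm:energy}.

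\subsection{Further questions}

The discreteness of the spectrum is used in the proof of Theorem \ref{thm:energy}, so Liouville theory itself is not covered. We do not prove that $e^{-\beta\bH}$ is of trace class. Finally, the argument needs the whole Virasoro algebra, and it gives no information on the problem of \cite{KQR} in dimension three or more.

\subsubsection{Organization of the paper}
Section \ref{sec:markov} contains two estimates on Markovian vector fields. Theorem \ref{thm:energy} is proved in Section \ref{sec:energy}, where the central step is Proposition \ref{prop:mean}. The Wightman fields are constructed in Section \ref{sec:wightman} and the net in Section \ref{sec:net}.

\section{Markovian vector fields and their generators}\label{sec:markov}

This section uses only (A1). We recall how the Virasoro algebra integrates, bound the generator of a Markovian vector field from below, and deduce a bound for general vector fields by polarization. Every statement has a counterpart for $(\tL_k)$, in which all objects carry a tilde.

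\subsection{Integration of the Virasoro algebra}

We identify functions on the unit circle $\T$ with $2\pi$-periodic functions of $u$. For $f\in C^\infty(\T)$, let
\[
\bT(f):=\sum_{k\in\Z}\hat f_k\bL_k,\qquad \hat f_k=\frac1{2\pi}\int_0^{2\pi}f(u)e^{-iku}\dd u .
\]
For $\gamma\in\mc G$ we write $\gamma_*f=(\gamma'f)\circ\gamma^{-1}$ and $\{\gamma,u\}=(\gamma''/\gamma')'-\frac12(\gamma''/\gamma')^2$. By (A1), $\mc H$ is a direct sum of tensor products of two unitary highest weight modules, so the following classical result applies.

\begin{proposition}[\cite{GW,TL,FH}]\label{prop:diff}
The map $(f,\xi)\mapsto\bT(f)\xi$ is continuous from $C^\infty(\T)\times\mc D$ to $\mc D$, and $[\bT(f_1),\bT(f_2)]=0$ if $f_1,f_2$ have disjoint supports. For real $f$, the operator $\bT(f)$ is essentially self-adjoint on $\mc D$, the group $e^{is\bT(f)}$ preserves $\mc D$, and its orbits are smooth in $\mc D$. There is a projective unitary representation $U$ of $\mc G$, commuting with $\tilde U$, which maps the flow of $f\pl_u$ to $e^{is\bT(f)}$ and satisfies
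\begin{equation}\label{schwarz}
U(\gamma)\bT(f)U(\gamma)^*=\bT(\gamma_*f)-\frac{c}{24\pi}\int_0^{2\pi}f\,\Big(\{\gamma,u\}+\frac{\gamma'^2-1}{2}\Big)\dd u .
\end{equation}
\end{proposition}

We also use that the group of orientation preserving diffeomorphisms of $\T$ is simple, as is the group of compactly supported diffeomorphisms of an open interval (see \cite{Ban}). Each of them is therefore generated by flows, and so is $\mc G$. In particular $U(\gamma)\mc D=\mc D$.

\subsection{Lower bound and polarization}

For real $f$, the vector field $-zf\pl_z$ along $\T$ points into the disk exactly when $f>0$. Following \cite{BGKRV}, we then call it \emph{Markovian}, although we do not ask that it extend holomorphically to the disk. Its generator is $\bT(f)$, and $f=1$ gives the dilation.

\begin{lemma}\label{lem:markov}
Let $f>0$ be smooth, let $\ell=\frac1{2\pi}\int_0^{2\pi}\dd u/f$, and let $\gamma\in\mc G$ satisfy $\gamma'=1/(\ell f)$. Then
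\begin{equation}\label{conj}
U(\gamma)\bT(f)U(\gamma)^*=\ell^{-1}\bL_0+\kappa(f),\qquad \kappa(f)\geq-\frac c{48\pi}\int_0^{2\pi}\frac{f'^2}{f}\,\dd u ,
\end{equation}
where $\kappa(f)\in\R$. In particular $\bT(f)\geq\kappa(f)$. Moreover, for real $\chi\in C^\infty(\T)$ and $\xi\in\mc D$,
\begin{equation}\label{qei}
\cjg\xi,\bT(\chi^2)\xi\cjd\geq-\frac c{12\pi}\,\|\xi\|^2\int_0^{2\pi}\chi'^2\,\dd u .
\end{equation}
\end{lemma}

\begin{proof}
We have $\gamma_*f=1/\ell$ and $f\{\gamma,u\}=-f''+f'^2/(2f)$. Thus \eqref{schwarz} gives
\[
\kappa(f)=\frac c{24}(\hat f_0-\ell^{-1})-\frac c{48\pi}\int_0^{2\pi}\frac{f'^2}f\,\dd u,
\]
and $\ell\hat f_0\geq1$ by the Cauchy--Schwarz inequality. For \eqref{qei}, take $f=\chi^2+\delta$, so that $f'^2/f\leq4\chi'^2$, and let $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:polar}
Let $E\geq1$, $\psi\in F_{\leq E}$ and $\mu_k\in\C$ with $|\mu_k|\leq1$. Then
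\[
\Big\|\sum_{1\leq k\leq E}\mu_k\bL_k\psi\Big\|\leq\Big(4+\frac c{12}\Big)E^2\,\|\psi\| .
\]
\end{lemma}

\begin{proof}
Let $f$ be the real or the imaginary part of $g=\sum_{1\leq k\leq E}\mu_ke^{iku}$. Then $|f|\leq E$ and $\int_0^{2\pi}f'^2\leq2\pi E^3$. The functions $2E\pm f$ are at least $E$, so they define Markovian fields, and Lemma \ref{lem:markov} gives $2E\bL_0\pm\bT(f)\geq-cE^2/24$. Since $\bL_0\leq\bH$, we get $\|\Pi_E\bT(f)\Pi_E\|\leq(2+c/24)E^2$. The claim follows because $\bT(g)$ preserves $F_{\leq E}$.
\end{proof}

\section{Energy bounds}\label{sec:energy}

Here we prove Theorem \ref{thm:energy}. We collect the matrix elements of all fields between two states into one vector, whose squared norm is a four-point function. On the diagonal, this function is also a squared norm in the crossed channel. There we apply Lemma \ref{lem:markov}, and the Ward identity translates the result back to the first channel.

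The following consequences of (A1) and (A2), where $\lambda>0$, will be used without comment:
\[
\lambda^{\bH}Y(a,z)\lambda^{-\bH}=Y(\lambda^{\bH}a,\lambda z),\quad
\sigma Y(a,z)\sigma=Y(\sigma a,-z),\quad
\lambda^{\bH}\bK\lambda^{-\bH}=\lambda^{-1}\bK,\quad \sigma\bK\sigma=-\bK .
\]

\subsection{A four-point function with two positive expansions}

For $\psi_1,\psi_2\in F$, set
\[
W(\psi_1,\psi_2):=Y(\sigma e^{\bK}\psi_2,-1)\,e^{\bK}\psi_1\in\widehat F .
\]
By (A2) and by \eqref{inv} at $x=-1$, we have for all $v\in F$
\begin{equation}\label{defW}
(\psi_1,Y(v,1)\psi_2)=(e^{\bK}\psi_1,Y(\psi_2,-1)v)=(W(\psi_1,\psi_2),v).
\end{equation}
Let $0<\eps<1$ and $\rho=\sqrt{1-\eps}$. By (A4) and \eqref{defW},
\begin{equation}\label{defG}
G(\psi_1,\psi_2,a,b):=(\psi_1,Y(a,1)Y(b,\rho^2)\psi_2)=(W(\psi_1,\psi_2),Y(b,-\eps)a),
\end{equation}
and both series converge absolutely. We also introduce
\begin{equation}\label{defZ}
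Z(\psi_1,\psi_2,\psi_3,\psi_4):=G(\psi_1,\psi_2,\eps^{\bH}e^{\bK}\psi_3,\sigma\eps^{\bH}e^{\bK}\psi_4)=(W(\psi_1,\psi_2),\eps^{\bH}W(\psi_3,\psi_4)).
\end{equation}

\begin{lemma}\label{lem:norm}
Let $\beta,\psi\in F$ and $\Phi:=Y(\beta,\rho)\psi$. Set
\begin{equation}\label{vectors}
\psi_1=\rho^{-\bH}\theta\psi,\qquad\psi_2=\rho^{\bH}\psi,\qquad a=e^{\bK}\sigma\rho^{-\bH}\theta\beta,\qquad b=\rho^{\bH}\beta .
\end{equation}
Then $\Phi\in\mc D$ and
\begin{equation}\label{normPhi}
\|\Phi\|^2=G(\psi_1,\psi_2,a,b),\qquad \rho^k\cjg\Phi,\bL_k\Phi\cjd=(\psi_1,Y(a,1)\bL_kY(b,\rho^2)\psi_2).
\end{equation}
If $\beta=\sigma\eps^{\bH}e^{\rho\bK}\theta\psi$, then $a=\eps^{\bH}e^{\bK}\theta\psi_1$ and $b=\sigma\eps^{\bH}e^{\bK}\theta\psi_2$, so that
\begin{equation}\label{twonorms}
\|\Phi\|^2=Z(\psi_1,\psi_2,\theta\psi_1,\theta\psi_2)=\|\eps^{\bH/2}W(\psi_1,\psi_2)\|^2 .
\end{equation}
\end{lemma}

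\begin{proof}
In $\widehat F$ we have $\rho^{\bH}\Phi=Y(b,\rho^2)\psi_2$. For $v\in F$, \eqref{inv} gives
\[
\cjg\rho^{-\bH}\Phi,v\cjd=(Y(\rho^{-\bH}\theta\beta,1)\psi_1,v)=(\psi_1,Y(a,1)v).
\]
Take $v=\Pi_{h,\tilde h}\rho^{\bH}\Phi$ and sum over the weights. This proves the first identity in \eqref{normPhi}, and shows that $\Phi\in\mc H$. As this holds for all $\beta,\psi$ and $\rho$, the vector $\lambda^{\bH}\Phi=Y(\lambda^{\bH}\beta,\lambda\rho)\lambda^{\bH}\psi$ lies in $\mc H$ for $1<\lambda<1/\rho$. Hence $\Phi\in\mc D$. The second identity is obtained in the same way, using $\bL_k\rho^{\bH}=\rho^k\rho^{\bH}\bL_k$.

For the particular choice of $\beta$, we find $b=\sigma\eps^{\bH}e^{\bK}\rho^{\bH}\theta\psi$ and
\[
a=e^{\bK}\eps^{\bH}e^{\rho^2\bK}\rho^{-\bH}\psi=\eps^{\bH}e^{(\eps+\rho^2)\bK}\rho^{-\bH}\psi=\eps^{\bH}e^{\bK}\theta\psi_1 .
\]
Finally $W(\theta\psi_1,\theta\psi_2)=\theta W(\psi_1,\psi_2)$ by (A3), which gives \eqref{twonorms}.
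\end{proof}

The lemma shows in particular that $\lambda^{\bH}Y(b,\pm1)a\in\mc H$ for all $a,b\in F$ and $0<\lambda<1$.

\subsection{The Ward identity}

In \eqref{defZ} the vectors $\psi_1,\dots,\psi_4$ are inserted at $\infty,0,1,\rho^2$. The local coordinates adapted to this formula are
\[
w_1=\frac1z,\qquad w_2=z,\qquad w_3=\frac{z-1}{z-\rho^2},\qquad w_4=\frac{z-\rho^2}{z-1}.
\]

\begin{lemma}\label{lem:ward}
Let $\psi_1,\dots,\psi_4\in F$, $a=\eps^{\bH}e^{\bK}\psi_3$ and $b=\sigma\eps^{\bH}e^{\bK}\psi_4$. Denote by $Z_{i,k}$ the value of \eqref{defZ} when $\psi_i$ is replaced by $\bL_k\psi_i$. The series
\[
q(z):=\sum_{k\in\Z}q_kz^{-k-2},\qquad q_k:=(\psi_1,Y(a,1)\bL_kY(b,\rho^2)\psi_2),
\]
converges for $\rho^2<|z|<1$ to a rational function. For some $\alpha\in\C$,
\begin{equation}\label{ward}
q(z)=\frac{\alpha}{z(z-1)(z-\rho^2)}+R(z),\qquad
R:=\sum_{i=1}^4\Big(\frac{Z_{i,0}}{1-w_i}+\sum_{k\geq1}Z_{i,k}w_i^{-k}\Big)\Big(\frac{w_i'}{w_i}\Big)^2 .
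\end{equation}
Moreover,
\begin{equation}\label{flux}
(W(\psi_1,\psi_2),\bL_0\,\eps^{\bH}W(\psi_3,\psi_4))=\frac1{2\pi i}\oint_{|z-1|=\sqrt\eps}(z-1)\,q(z)\,\dd z .
\end{equation}
\end{lemma}

\begin{proof}
Write $G[\bL_ka]$ for $G(\psi_1,\psi_2,\bL_ka,b)$, and similarly for the other arguments. Moving $\bL_k$ to the right or to the left with \eqref{comm}, we obtain
\begin{equation}\label{leftright}
q_k=G[\bL_k\psi_2]+\sum_{j\geq-1}\binom{k+1}{j+1}\rho^{2(k-j)}G[\bL_jb]
=G[\bL_{-k}\psi_1]-\sum_{j\geq-1}\binom{k+1}{j+1}G[\bL_ja].
\end{equation}
We use the first expression for $k\geq-1$ and the second for $k\leq-2$. Summing the binomial series gives the finite sum
\begin{equation}\label{partial}
q(z)=\sum_{k\geq2}G[\bL_k\psi_1]z^{k-2}+\sum_{k\geq-1}\Big(\frac{G[\bL_k\psi_2]}{z^{k+2}}+\frac{G[\bL_ka]}{(z-1)^{k+2}}+\frac{G[\bL_kb]}{(z-\rho^2)^{k+2}}\Big).
\end{equation}

We claim that, for each $i$, the quadratic differential $q(z)\dd z^2$ equals
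\begin{equation}\label{polarpart}
\sum_{k\geq-1}Z_{i,k}\,w_i^{-k-2}\dd w_i^2
\end{equation}
up to a term which is holomorphic at $w_i=0$. For $i=2$ this is read off from \eqref{partial}. For $i=1$, expand \eqref{partial} in $|z|>1$. By \eqref{leftright}, the coefficient of $z^{k-2}$ is $G[\bL_k\psi_1]$ for every $k$, and $z^{k-2}\dd z^2=w_1^{-k-2}\dd w_1^2$. For $i=3,4$, consider the formal series $T(x)=\sum_k\bL_kx^{-k-2}$. The Virasoro relations give
\[
\eps^{-\bH}T(x)\eps^{\bH}=\eps^{-2}T(x/\eps),\quad \sigma T(x)\sigma=T(-x),\quad e^{-\bK}T(x)e^{\bK}=(1+x)^{-4}\,T\Big(\frac x{1+x}\Big).
\]
Now $x/(1+x)$ equals $w_3$ for $x=(z-1)/\eps$, and equals $w_4$ for $x=-(z-\rho^2)/\eps$. Therefore, as formal Laurent series,
\[
T(z-1)a\,\dd z^2=\eps^{\bH}e^{\bK}\,T(w_3)\psi_3\,\dd w_3^2,\qquad
T(z-\rho^2)b\,\dd z^2=\sigma\eps^{\bH}e^{\bK}\,T(w_4)\psi_4\,\dd w_4^2,
\]
and the claim follows.

The $i$-th term of $R\,\dd z^2$ agrees with \eqref{polarpart} up to a simple pole at $w_i=0$. Its other poles are simple and lie at $w_i=1$ and $w_i=\infty$, which belong to $\{\infty,0,1,\rho^2\}$. Hence $(q-R)\dd z^2$ has at most simple poles, all in this set. Such a differential is a multiple of $\dd z^2/(z(z-1)(z-\rho^2))$, which proves \eqref{ward}.

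The contour in \eqref{flux} encloses the poles $1$ and $\rho^2$ only. By \eqref{partial}, the integral equals $G[\bL_0a]+G[\bL_0b]-\eps G[\bL_{-1}b]$. By \eqref{defG} and by \eqref{comm} with $k=0$ and $z=-\eps$, this is $(W(\psi_1,\psi_2),\bL_0Y(b,-\eps)a)$, which is the left-hand side of \eqref{flux}.
\end{proof}

\subsection{The mean dimension in the crossed channel}

From now on we fix $E\geq1$ and take $\eps=(10E)^{-2}$, so that $\rho^{-E}\leq2$. Define
\[
N:=\sup\big\{\|\eps^{\bH/2}W(\psi_1,\psi_2)\|\ \big|\ \psi_1,\psi_2\in F_{\leq E},\ \|\psi_1\|,\|\psi_2\|\leq1\big\}.
\]
This number is finite because $F_{\leq E}$ has finite dimension. By \eqref{defZ},
\begin{equation}\label{boundZ}
|Z(\psi_1,\psi_2,\psi_3,\psi_4)|\leq N^2\prod_{i=1}^4\|\psi_i\|\qquad\text{for }\psi_1,\dots,\psi_4\in F_{\leq E}.
\end{equation}

\begin{proposition}\label{prop:mean}
There is $C_0>0$, depending only on $c$ and $\tilde c$, such that every unit vector $\psi\in F_{\leq E}$ satisfies
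\[
\big\|\bH^{1/2}\eps^{\bH/2}\,W(\rho^{-\bH}\theta\psi,\rho^{\bH}\psi)\big\|^2\leq C_0N^2 .
\]
\end{proposition}

\begin{proof}
In this proof $C$ denotes constants that depend only on $c$. Take $\psi_1,\psi_2$ and $\Phi$ as in \eqref{twonorms}, and apply Lemma \ref{lem:ward} with $\psi_3=\theta\psi_1$ and $\psi_4=\theta\psi_2$. The four vectors belong to $F_{\leq E}$ and have norm at most $2$.

We first estimate $R$ in the annulus $\mc N=\{\frac12\sqrt\eps\leq|z-1|\leq3\sqrt\eps\}$. Recall that $\sqrt\eps=1/(10E)$ and note that
\[
w_2-1=z-1,\qquad w_4-1=\frac{\eps}{z-1},\qquad w_1w_2=w_3w_4=1,\qquad \frac{w_4'}{w_4}=\frac{-\eps}{(z-1)(z-\rho^2)} .
\]
It follows that on $\mc N$, for all $i$ and $1\leq k\leq E$,
\[
|1-w_i|^{-1}\leq CE,\qquad |w_i|^{-k}\leq C,\qquad |w_i'/w_i|\leq C .
\]
We have $\bL_k\psi_i=0$ for $k>E$. By Lemma \ref{lem:polar}, the vector
\[
(1-w_i)^{-1}\bL_0\psi_i+\sum_{k\geq1}w_i^{-k}\bL_k\psi_i
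\]
has norm at most $CE^2$. It lies in $F_{\leq E}$, since no raising operator occurs. Thus \eqref{boundZ} applies and yields
\begin{equation}\label{boundR}
|R(z)|\leq CN^2/\eps\qquad\text{for }z\in\mc N .
\end{equation}
We insert \eqref{ward} in \eqref{flux}. The first term contributes $\alpha/\rho^2$, so
\begin{equation}\label{meanalpha}
\big\|\bL_0^{1/2}\eps^{\bH/2}W(\psi_1,\psi_2)\big\|^2\leq\rho^{-2}\,\mathrm{Re}\,\alpha+CN^2 .
\end{equation}

It remains to bound $\mathrm{Re}\,\alpha$ from above. Fix a nonzero real function $\chi_0\in C_c^\infty((1,2))$, and let $\chi$ be the $2\pi$-periodic function equal to $\chi_0(u/\sqrt\eps)$ on $[0,2\pi]$. Put $z=\rho e^{iu}$. Then $|1-z|^2=(1-\rho)^2+4\rho\sin^2(u/2)$, so $z\in\mc N$ when $u\in\supp\chi$. Also $z-\rho^2=z(1-\bar z)$. By \eqref{normPhi} and \eqref{ward},
\[
\cjg\Phi,\bT(\chi^2)\Phi\cjd=\frac1{2\pi}\int_0^{2\pi}\chi^2\,z^2q(z)\,\dd u
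=\frac1{2\pi}\int_0^{2\pi}\chi^2\Big(-\frac{\alpha}{|1-z|^2}+z^2R(z)\Big)\dd u .
\]
The coefficient of $\alpha$ is negative. The lower bound \eqref{qei}, together with \eqref{boundR} and $\|\Phi\|^2\leq16N^2$, therefore gives
\[
\mathrm{Re}\,\alpha\int_0^{2\pi}\frac{\chi^2\,\dd u}{|1-z|^2}\leq CN^2\int_0^{2\pi}\big(\chi'^2+\eps^{-1}\chi^2\big)\dd u\leq\frac{CN^2}{\sqrt\eps}.
\]
The integral on the left is at least $(9\sqrt\eps)^{-1}\int\chi_0^2$. Hence $\mathrm{Re}\,\alpha\leq CN^2$, and the left-hand side of \eqref{meanalpha} is at most $CN^2$.

All insertion points are real, so the same argument applies to $(\tL_k)$ and gives the same bound with $\tL_0$ and $\tilde c$. We add the two bounds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:energy}}

By \eqref{defW}, $\|\Pi_EY(a,1)\Pi_E\|\leq N\|\eps^{-\bH/2}a\|$. It thus suffices to bound $N$ independently of $E$.

We first reduce to finitely many fields. The map $B(\psi',\psi):=\eps^{\bH/2}W(\rho^{-\bH}\theta\psi',\rho^{\bH}\psi)$ is sesquilinear on $F_{\leq E}$. Polarization and the bound $\rho^{-E}\leq2$ give $N\leq4\|B(\psi,\psi)\|$ for some unit vector $\psi\in F_{\leq E}$. Let $\Lambda:=32C_0$. By Proposition \ref{prop:mean},
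\[
N^2\leq16\|\Pi_\Lambda B(\psi,\psi)\|^2+16\Lambda^{-1}C_0N^2=16\|\Pi_\Lambda B(\psi,\psi)\|^2+\tfrac12N^2 .
\]
Let $\mc B$ be a homogeneous orthonormal basis of $F_{\leq\Lambda}$, and let $\Delta_v$ be the dimension of $v\in\mc B$. The set $\mc B$ is finite and does not depend on $E$. Since $N<\infty$, \eqref{defW} gives
\begin{equation}\label{light}
N^2\leq128\sum_{v\in\mc B}\eps^{\Delta_v}\|\Pi_EY(v,1)\Pi_E\|^2 .
\end{equation}

Next we show that each term of this sum is bounded by a multiple of $N$. Let $\eta=\sqrt\eps/2$ and $r=\sqrt{1-\eta}$, so that $r^{-E}\leq2$. For $v\in\mc B$ and $\xi\in F_{\leq E}$, we apply \eqref{normPhi} and \eqref{defG} with $(\eta,r)$ in place of $(\eps,\rho)$. With $a=e^{\bK}\sigma r^{-\bH}\theta v$ and $b=r^{\bH}v$, we get
\[
\|Y(v,r)\xi\|^2=\big(\eps^{\bH/2}W(r^{-\bH}\theta\xi,r^{\bH}\xi),\ 2^{-\bH}Y(\eta^{-\bH}b,-1)\eta^{-\bH}a\big).
\]
The first vector has norm at most $2N\|\xi\|^2$. The vectors $a,b$ lie in $F_{\leq\Delta_v}$ and are bounded uniformly in $E$. The bilinear map $(a',b')\mapsto2^{-\bH}Y(b',-1)a'$ from $F_{\leq\Lambda}\times F_{\leq\Lambda}$ to $\mc H$ is bounded and does not depend on $E$. Hence
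\[
\|Y(v,r)\xi\|^2\leq C\eta^{-2\Delta_v}N\|\xi\|^2,
\]
with $C$ independent of $E$. Since $Y(v,1)=r^{\Delta_v}r^{-\bH}Y(v,r)r^{\bH}$ and $\eta^2=\eps/4$, we obtain $\eps^{\Delta_v}\|\Pi_EY(v,1)\Pi_E\|^2\leq C'N$. Then \eqref{light} gives $N^2\leq C_FN$ with $C_F$ independent of $E$, as required. \qed

\section{Wightman fields}\label{sec:wightman}

We now pass to real time. Theorem \ref{thm:energy} turns the forms \eqref{deffield} into operators. We describe how flows act on these operators, and use this to reduce local commutativity to a region where the Euclidean OPE converges.

\subsection{Smeared fields}

For $a\in F_{\leq\Delta}$, $g\in C_c^\infty(\R^2)$ and $E\geq1$, Theorem \ref{thm:energy} gives
\begin{equation}\label{L1}
\|\Pi_E\,\phi(g\otimes a)\,\Pi_E\|\leq C_aE^\Delta\|g\|_{L^1}.
\end{equation}

\begin{lemma}\label{lem:smear}
Let $s\geq0$ and let $m\geq s+\Delta+2$ be an integer. There is $C$, depending on $a,s,m$, such that
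\[
\|\phi(g\otimes a)\xi\|_s\leq C\,|g|_m\,\|\xi\|_{s+\Delta}\quad\text{for all }\xi\in F,\qquad |g|_m:=\sum_{n\leq m}\|(\pl_u+\pl_{\tilde u})^ng\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Let $Q_j$ be the spectral projection of $\bH$ on $[j,j+1)$. If $X=Q_jXQ_k$, then
\[
[\bH,X]=(j-k)X+(\bH-j-\tfrac12)X-X(\bH-k-\tfrac12),
\]
so $\|[\bH,X]\|\geq(|j-k|-1)\|X\|$. On the other hand, $i[\bH,\phi(g\otimes a)]=-\phi((\pl_u+\pl_{\tilde u})g\otimes a)$. Using this $m$ times when $|j-k|\geq2$, and then \eqref{L1}, we get
\[
\|Q_j\phi(g\otimes a)Q_k\|\leq C|g|_m\,(1+\max(j,k))^\Delta\,(1+|j-k|)^{-m}.
\]
After multiplication by $(1+j)^s(1+k)^{-s-\Delta}$, the right-hand side is at most $C|g|_m(1+|j-k|)^{-2}$. Schur's test concludes the proof.
\end{proof}

Since $F$ is dense in $\mc D$, each $\phi(g)$ extends continuously to $\mc D$. By (A3), the adjoint of the form $Y(a,1)$ is $Y(e^{\bK}\sigma\theta a,1)$. This proves statement 1) of Theorem \ref{thm:wightman}.

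\subsection{Action of the flows}

Subtract from \eqref{comm} at $z=1$ the same identity for $k=0$, conjugate as in \eqref{deffield}, and sum over $k$. For $f\in C^\infty(\T)$ and $g\in\mc T$ we obtain, on $\mc D$,
\begin{equation}\label{commT}
i[\bT(f),\phi(g)]=\phi(\delta_fg),\qquad \delta_fg:=-\pl_u(fg)+M_f(u)g,
\end{equation}
where
\[
M_f(u):=i\sum_{k\in\Z}\hat f_ke^{iku}\Big(k\bL_0+\sum_{j\geq1}\binom{k+1}{j+1}\bL_j\Big).
\]
The operator $M_f(u)$ preserves each $F_{\leq\Delta}$. On that space the bracket is a polynomial in $k$ without constant term, so $M_f(u)$ is a finite linear combination of $f'(u),f''(u),\dots$ with matrix coefficients. In particular,
\begin{equation}\label{affine}
M_f=f'\,\mathsf L\quad\text{where $f$ is affine},\qquad \mathsf L:=\bL_0+\sum_{j\geq1}\frac{(-1)^{j-1}}{j(j+1)}\bL_j .
\end{equation}
The operator $\mathsf L$ is the grading operator of the cylinder used by Zhu \cite{Zhu}.

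Let $f$ be real and let $g_s\in\mc T$ solve the linear transport equation $\pl_sg_s=\delta_fg_s$ with $g_0=g$. The support of $g_s$ is the image of that of $g$ under the flow of $f\pl_u$. For $\xi,\xi'\in\mc D$, the function $s\mapsto\cjg e^{is\bT(f)}\xi',\phi(g_s)e^{is\bT(f)}\xi\cjd$ is differentiable by Proposition \ref{prop:diff} and Lemma \ref{lem:smear}, and its derivative vanishes by \eqref{commT}. Thus
\begin{equation}\label{flow}
e^{is\bT(f)}\phi(g)e^{-is\bT(f)}=\phi(g_s)\qquad\text{on }\mc D .
\end{equation}

\begin{lemma}\label{lem:scale}
Let $J$ be an open interval of length less than $2\pi$, let $u_0\in J$ and $0<\lambda\leq1$. Suppose that $\gamma\in\mc G$ satisfies $\gamma(u)=u_0+\lambda(u-u_0)$ on $J$. If $g\in\mc T$ is supported in $J\times\R$, then
\[
U(\gamma)\phi(g)U(\gamma)^*=\phi(g^\gamma),\qquad g^\gamma(u,\tilde u):=\lambda^{-1}\lambda^{\mathsf L}\,g(\gamma^{-1}(u),\tilde u).
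\]
\end{lemma}

\begin{proof}
Choose a real $f\in C^\infty(\T)$ equal to $(u-u_0)\log\lambda$ on $J$. Its flow maps $J$ into $J$ for positive times, and its time one map $\gamma_1$ agrees with $\gamma$ on $J$. By \eqref{affine} and \eqref{flow}, the formula holds for $\gamma_1$.

The map $\gamma_2=\gamma_1^{-1}\gamma$ is the identity on $J$. Let $J_0\subset J$ be a compact interval with $\supp g\subset J_0\times\R$. On the circle, $\gamma_2$ has compact support in the open arc complementary to $J_0$. It is therefore a product of flows of vector fields that vanish near $J_0$. By \eqref{flow}, each of these flows commutes with $\phi(g)$.
\end{proof}

\subsection{Local commutativity}

\begin{proposition}\label{prop:local}
If $g,g'\in\mc T$ have spacelike separated supports, then $[\phi(g),\phi(g')]=0$ on $\mc D$.
\end{proposition}

\begin{proof}
By a partition of unity and periodicity, we may assume that \eqref{spacelike} holds on $\supp g\times\supp g'$. The projections of both supports on each light-cone axis then lie in one interval of length less than $2\pi$. By Lemma \ref{lem:scale} and its counterpart for $\tilde U$, we may assume that both differences in \eqref{spacelike} are smaller than $1/3$. This gives
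\begin{equation}\label{close}
|t-t'|<x-x'<1/3\qquad\text{on }\supp g\times\supp g' .
\end{equation}
By linearity and continuity, it suffices to treat two homogeneous fields $a,b$, smeared with scalar functions $g,g'$, between homogeneous vectors $\psi',\psi\in F$.

Write $a[t,x]=a(t+x,t-x)$, and define by summation over intermediate weights
\[
\Gamma_-(t,x)=\cjg\psi',a[t,x]\,b[0,0]\psi\cjd,\qquad \Gamma_+(t,x)=\cjg\psi',b[0,0]\,a[t,x]\psi\cjd .
\]
For $t=-i\tau$ we have $a[t,x]=z^{h_a}\bar z^{\tilde h_a}Y(a,z)$ with $z=e^{\tau+ix}$. By (A4), $\Gamma_\pm$ converges absolutely and is holomorphic in $t$ for $\pm\mathrm{Im}\,t>0$. Consider also the series
\[
\Gamma_0(t,x)=z^{h_a}\tilde z^{\tilde h_a}\sum_{h,\tilde h}(z-1)^{h-h_a-h_b}(\tilde z-1)^{\tilde h-\tilde h_a-\tilde h_b}\,\big\cjg\psi',Y(\Pi_{h,\tilde h}Y(a,1)b,1)\psi\big\cjd,
\]
where $z=e^{i(t+x)}$ and $\tilde z=e^{i(t-x)}$, on the convex set $\{(t,x)\in\C\times\R\mid |t|<x<1/3\}$. On this set $|z-1|$ and $|\tilde z-1|$ are positive and smaller than $e^{2/3}-1<1$. We choose continuous logarithms of $z-1$ and $\tilde z-1$ which are complex conjugate for imaginary $t$. The exponents are real and bounded below, so the absolute convergence in (A4) implies locally uniform convergence. Hence $\Gamma_0$ is continuous, and holomorphic in $t$. By (A4) it agrees with $\Gamma_\pm$ for imaginary $t$, and therefore on the half-disks $\{|t|<x,\ \pm\mathrm{Im}\,t>0\}$.

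Let $(h,\tilde h)$ and $(h',\tilde h')$ now denote the weights of $\psi$ and $\psi'$. For $\delta>0$,
\begin{align*}
\cjg\psi',\phi(g\otimes a)e^{-\delta\bH}\phi(g'\otimes b)\psi\cjd&=e^{-\delta(h'+\tilde h')}\int gg'\,e^{iu'(h'-h)+i\tilde u'(\tilde h'-\tilde h)}\,\Gamma_-(t-t'-i\delta,x-x'),\\
\cjg\psi',\phi(g'\otimes b)e^{-\delta\bH}\phi(g\otimes a)\psi\cjd&=e^{-\delta(h+\tilde h)}\int gg'\,e^{iu'(h'-h)+i\tilde u'(\tilde h'-\tilde h)}\,\Gamma_+(t-t'+i\delta,x-x').
\end{align*}
By \eqref{close}, for small $\delta$ we can replace $\Gamma_\pm$ by $\Gamma_0$. The two expressions thus have the same limit as $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wightman}}\label{sec:proofW}

Statements 1) and 2) have been proved. For 3), Theorem \ref{thm:energy} shows that $e^{-\delta\bH}Y(a,1)e^{-\delta\bH}$ is bounded for every $\delta>0$. Hence, for homogeneous $a_j$,
\[
\cjg\Omega,a_1[t_1,x_1]\cdots a_n[t_n,x_n]\Omega\cjd,\qquad \mathrm{Im}\,t_1<\dots<\mathrm{Im}\,t_n,
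\]
is a matrix element of a product of bounded operators, and it is holomorphic in the $t_j$. For $t_j=-i\tau_j$ and $z_j=e^{\tau_j+ix_j}$, it is the Euclidean correlation function
\[
\prod_jz_j^{h_j}\bar z_j^{\tilde h_j}\,\cjg\Omega,Y(a_1,z_1)\cdots Y(a_n,z_n)\Omega\cjd,
\]
the intermediate sums being taken in order of increasing energy. Smearing in $\mathrm{Re}\,t_j$ and $x_j$ gives $\cjg\Omega,\phi(g_1\otimes a_1)e^{-\delta_1\bH}\cdots e^{-\delta_{n-1}\bH}\phi(g_n\otimes a_n)\Omega\cjd$, with $\delta_j=\mathrm{Im}(t_{j+1}-t_j)$. The operators $e^{-\delta\bH}$ are contractions for each norm $\|\cdot\|_s$ and tend strongly to the identity on $\mc D$. By 1), the limit as all $\delta_j\to0$ is the vacuum expectation value.

For 4) we check the axioms in turn. A Schwartz function of $(y,\tilde y)$, multiplied by powers of $\dd u/\dd y$ and $\dd\tilde u/\dd\tilde y$ and extended by zero, is a smooth function of $(u,\tilde u)$ supported in $[-\pi,\pi]^2$. This correspondence is continuous, so the fields are tempered by Lemma \ref{lem:smear}. The family is closed under adjoints by 1), and it is local by 2).

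If $a\in F_{h,\tilde h}$ is quasi-primary and $f$ is a combination of $1,\cos u,\sin u$, then $M_fa=hf'a$. Thus \eqref{flow} says that the field is covariant, with weights $(h,\tilde h)$, under the two M\"obius groups. These fix $\Omega$ and contain the Poincar\'e group. The translations of $y$ are generated by $\bT(1+\cos u)$. In a unitary lowest weight representation of the M\"obius group this operator is nonnegative, and it is injective unless the representation is trivial. The same holds for $\tilde y$. This gives the spectrum condition, and shows that a translation invariant vector lies in $F_{0,0}=\C\Omega$.

Finally, let $O$ be open and nonempty, and let $\xi\in\mc H$ be orthogonal to all $\phi(g)\Omega$ with $\supp g\subset O$. The Fourier transform of the tempered distribution $\cjg\xi,a(u,\tilde u)\Omega\cjd$ is supported in a quadrant. The distribution vanishes on $O$, hence everywhere by the edge of the wedge theorem. So $\xi$ is orthogonal to $\Pi_{h,\tilde h}Y(a,1)\Omega$, which equals $a$ when $a\in F_{h,\tilde h}$. Therefore $\xi=0$. Moreover, $F$ is spanned by the $\bL_{-1}^j\tL_{-1}^ka$ with $a$ quasi-primary, and $(\bL_{-1}a)(u,\tilde u)=(-i\pl_u-h_a)a(u,\tilde u)$ for homogeneous $a$. Each $\phi(g)$ is thus a finite sum of smeared quasi-primary fields with supports in $\supp g$, and $\Omega$ is cyclic for these fields. \qed

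\section{Local energy bounds and the conformal net}\label{sec:net}

By Lemma \ref{lem:markov}, Theorem \ref{thm:energy} has a version for the generator of any Markovian vector field. Since the exponent is exactly the dimension of the field, the constant stays bounded when the vector field degenerates to one with compact support. This bounds each field by an operator localized near its support, and Theorem \ref{thm:net} follows as in \cite{CTW}.

\subsection{Local Hamiltonians}

Let $g\in\mc T$ be supported in the double cone $O=I\times\tilde I$. Choose open intervals $J,\tilde J$, relatively compact in $I,\tilde I$, such that $\supp g\subset J\times\tilde J$. Choose $\chi\in C^\infty(\T;[0,1])$ equal to $1$ on $J$ and supported in $I+2\pi\Z$, and $\tilde\chi$ in the same way. Set
\[
\bS:=\bT(\chi^2)+\widetilde\bT(\tilde\chi^2)+\kappa_0+1,\qquad \kappa_0:=\frac1{12\pi}\int_0^{2\pi}\big(c\,\chi'^2+\tilde c\,\tilde\chi'^2\big)\dd u .
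\]
By Proposition \ref{prop:diff}, $\bS$ is essentially self-adjoint on $\mc D$ and its unitary group preserves $\mc D$. By \eqref{qei}, $\bS\geq1$.

Let $\bS'$ be built in the same way from a double cone spacelike to $O$. The corresponding cutoff functions have disjoint supports in $\T$, so $[\bS,\bS']=0$ on $\mc D$. Differentiating in $s$, we see that $e^{is\bS}$ commutes with $\bS'$ on the core $\mc D$. Hence $\bS$ and $\bS'$ have a joint spectral measure $P$.

\begin{lemma}\label{lem:dense}
For all integers $m,m'\geq0$, the space $\bS^m\bS'^{m'}\mc D$ is dense in $\mc H$. In particular $\mc D$ is a core for $\bS^m$.
\end{lemma}

\begin{proof}
Let $\zeta$ be orthogonal to this space and let $\xi\in\mc D$. Since $e^{is\bS+is'\bS'}$ preserves $\mc D$, the complex measure $\cjg\zeta,\dd P(x,x')\bS^m\bS'^{m'}\xi\cjd$ on $[1,\infty)^2$ has zero Fourier transform, so it vanishes. Integrating the bounded function $x^{-m}x'^{-m'}$ gives $\cjg\zeta,\xi\cjd=0$. The last statement follows from the case $m'=0$, because $\bS\geq1$.
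\end{proof}

\begin{proposition}\label{prop:localbound}
There are an integer $m$ and a constant $C$ such that $\|\phi(g)\xi\|\leq C\|\bS^m\xi\|$ for all $\xi\in\mc D$.
\end{proposition}

\begin{proof}
The operator $\mathsf H:=\mathsf L+\widetilde{\mathsf L}$ is the sum of $\bH$ and an operator that strictly lowers the energy. Every eigenvector of $\bH$ can therefore be corrected by terms of lower energy into an eigenvector of $\mathsf H$ with the same eigenvalue. By linearity, we may assume that $g=g_0\otimes a$ with $a\in F_{\leq\Delta}$ and $\mathsf Ha=\Delta a$. Fix an integer $p>\Delta$.

For $\ell>1$, let $f_\ell=\chi^2+\delta(1-\chi^2)$, where $\delta\in(0,1)$ is determined by $\frac1{2\pi}\int_0^{2\pi}\dd u/f_\ell=\ell$. Such a $\delta$ exists because $\chi$ vanishes on an interval, and $\delta\to0$ as $\ell\to\infty$. Define $\tilde f_\ell$ from $\tilde\chi$ with the same $\ell$, and let
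\[
\bS_\ell:=\bT(f_\ell)+\widetilde\bT(\tilde f_\ell)+\kappa_0+1 .
\]
Let $\gamma,\tilde\gamma$ be the diffeomorphisms of Lemma \ref{lem:markov} for $f_\ell,\tilde f_\ell$, normalized to fix a point of $J$ and of $\tilde J$. Put $\mc U=U(\gamma)\tilde U(\tilde\gamma)$. Since $f_\ell'^2/f_\ell\leq4\chi'^2$, \eqref{conj} gives
\[
\mc U\,\bS_\ell\,\mc U^*=\ell^{-1}\bH+\kappa_\ell\qquad\text{with }\kappa_\ell\geq1 .
\]
The maps $\gamma,\tilde\gamma$ are affine with slope $1/\ell$ on $J,\tilde J$. By Lemma \ref{lem:scale},
\[
X:=\mc U\phi(g)\,\mc U^*=\ell^{-\Delta}\phi(g_\ell\otimes a)\qquad\text{with }\|g_\ell\|_{L^1}=\|g_0\|_{L^1}.
\]
We apply \eqref{L1} with $E=2^j\ell$. The powers of $\ell$ cancel, and $\|\Pi_{2^j\ell}X\Pi_{2^j\ell}\|\leq C2^{j\Delta}\|g_0\|_{L^1}$ with $C$ independent of $\ell$.

Let $Q_0=\Pi_\ell$ and $Q_j=\Pi_{2^j\ell}-\Pi_{2^{j-1}\ell}$ for $j\geq1$. Then $\|Q_j\,\mc U\xi\|\leq2^{-(j-1)p}\|\bS_\ell^p\xi\|$. The series $\sum_{j,k\geq0}2^{\Delta\max(j,k)-p(j+k)}$ converges, so
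\[
|\cjg\xi',\phi(g)\xi\cjd|\leq C\|g_0\|_{L^1}\|\bS_\ell^p\xi'\|\,\|\bS_\ell^p\xi\|\qquad\text{for }\xi,\xi'\in\mc D,
\]
uniformly in $\ell$. As $\ell\to\infty$, we have $\bS_\ell^p\xi\to\bS^p\xi$ by Proposition \ref{prop:diff}. The same inequality thus holds with $\bS$ in place of $\bS_\ell$, for every $g_0$ supported in $J\times\tilde J$.

Since $\chi=\tilde\chi=1$ near the support of $g$, \eqref{commT} gives $[\bS,\phi(g)]=\phi(i(\pl_u+\pl_{\tilde u})g)$. With $g^{(j)}=i^j(\pl_u+\pl_{\tilde u})^jg$, we deduce
\[
|\cjg\bS^p\xi',\phi(g)\xi\cjd|\leq\sum_{j=0}^p\binom pj\big|\cjg\xi',\phi(g^{(j)})\bS^{p-j}\xi\cjd\big|\leq C\|\bS^p\xi'\|\,\|\bS^{2p}\xi\| .
\]
The vectors $\bS^p\xi'$ are dense by Lemma \ref{lem:dense}, so we can take $m=2p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:net}}

Let $A=\phi(g)$ and $A'=\phi(g')$, where $g,g'$ are supported in spacelike separated double cones. Let $\bS,\bS'$ be the associated local Hamiltonians, and let $A^\dagger$ be the formal adjoint of $A$. By Proposition \ref{prop:local} and \eqref{commT}, each of $A,A^\dagger,\bS$ commutes on $\mc D$ with each of $A',\bS'$.

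For $m$ large, Proposition \ref{prop:localbound} and Lemma \ref{lem:dense} provide bounded operators $B,B'$ such that
\[
B\bS^m\xi=A\xi,\qquad B'\bS'^m\xi=A'\xi,\qquad\xi\in\mc D .
\]
Since $\mc D$ is a core for $\bS^m$, the closure of $A$ is the closure of $B\bS^m$. It is thus affiliated with the von Neumann algebra generated by $B$ and $\bS^{-1}$, and similarly for $A'$. We show that these two algebras commute. We already know that $\bS^{-1}$ commutes with $\bS'^{-1}$. For $\xi\in\mc D$,
\begin{align*}
B\bS'^{-1}(\bS^m\bS'\xi)&=A\xi=\bS'^{-1}B(\bS^m\bS'\xi),\\
BB'(\bS^m\bS'^m\xi)&=AA'\xi=A'A\xi=B'B(\bS^m\bS'^m\xi).
\end{align*}
By Lemma \ref{lem:dense}, $B$ commutes with $\bS'^{-1}$ and with $B'$. In the same way $B'$ commutes with $\bS^{-1}$. Finally $B^*=\bS^{-m}A^\dagger$ on $\mc D$, so
\[
B^*B'(\bS'^m\xi)=\bS^{-m}A'A^\dagger\xi=\bS^{-m}B'\bS'^mA^\dagger\xi=B'B^*(\bS'^m\xi),
\]
and $B^*$ commutes with $B'$. The remaining relations follow by taking adjoints. As $g$ and $g'$ are arbitrary, this proves 1).

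By \eqref{flow}, conjugation by a flow maps the generators of $\mc A(O)$ onto those of the algebra of the transported double cone. Since flows generate $\mc G$, this proves the first part of 2). The second part is Lemma \ref{lem:scale} with $\lambda=1$.

For 3), the vectors $\phi(g)\Omega$ with $\supp g\subset O$ belong to the closure of $\mc A(O)\Omega$, and we saw in Section \ref{sec:proofW} that they are dense. A M\"obius invariant vector is annihilated by $\bH$, so it is a multiple of $\Omega$. \qed

\end{document}
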